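\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\Dec}{\mathsf{Dec}}

\begin{document}

\title{Distributed Vertex Coloring with\\ Almost Polynomial Savings in Palette Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many colors are needed to color a graph deterministically in $O(\log^* n)$ rounds of distributed communication. Here the $n$ vertices of the graph are processors, which exchange messages along the edges, and each must output a color that differs from those of its neighbors.

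Linial [Linial, 1987] showed that $O(\Delta^2)$ colors suffice, where $\Delta$ is the maximum degree. Later algorithms use fewer colors at the price of more time, and the best trade-off [Maus, 2021] saves a factor of $r^2$ in $O(r)$ extra rounds. This leaves open whether a constant number of extra rounds can save more than a constant factor.

We show that they can save an almost polynomial factor. Seven rounds, with messages of $O(\log\Delta)$ bits, turn Linial's coloring into a proper coloring with $\Delta^2/2^{(\log\Delta)^{1-o(1)}}$ colors.
\end{abstract}

\section{Introduction}

In a large network, a processor usually has to act long before it can hear from more than a tiny part of the system. A basic task of this kind is to choose a time slot or a frequency that no adjacent processor uses, which amounts to computing a proper vertex coloring of the network.

Such tasks are studied in the \emph{LOCAL model} \cite{Lin92,Pel00}. The network is a graph with $n$ vertices and maximum degree $\Delta$, and every vertex has a unique identifier of $O(\log n)$ bits. In each synchronous round, a vertex may send a message to each of its neighbors, and the cost of an algorithm is its number of rounds. If messages are limited to $O(\log n)$ bits, the model is called \emph{CONGEST}.

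Linial \cite{Lin92} proved that coloring a cycle with a constant number of colors takes $\Omega(\log^* n)$ rounds, and that $O(\log^* n)$ rounds suffice to color any graph deterministically with $O(\Delta^2)$ colors. A long line of work has reduced this palette by spending additional rounds whose number depends only on $\Delta$ \cite{SV93,KW06,BEK14,Bar16,FHK16,BEG18,MT20}. Most recently, Fuchs and Kuhn \cite{FK26} reached $\Delta+1$ colors in $O(\sqrt{\Delta}+\log^* n)$ rounds. Between the two extremes, the best trade-off is due to Maus \cite{Mau21}, who obtained $O(\Delta^2/r^2)$ colors in $O(r+\log^* n)$ rounds for any $1\le r\le\sqrt{\Delta}$.

In all of these algorithms, the factor saved over $\Delta^2$ is at most polynomial in the number of extra rounds. For a single round the quadratic bound is known to be optimal, once the input coloring has sufficiently many colors \cite{HKMS16}. It is therefore natural to ask whether Linial's palette is optimal for $O(\log^* n)$ rounds as well, at least up to polylogarithmic factors. We answer this question in the negative.

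\subsection{Our result}

We give a color reduction that takes a constant number of rounds and saves an almost polynomial factor. All logarithms are binary.

\begin{theorem}\label{main}
There is a deterministic CONGEST algorithm that, in $O(\log^* n)$ rounds, properly colors any graph on $n$ vertices of maximum degree $\Delta$ with $O(\Delta^{2-\delta})$ colors, where
$$\delta=\delta(\Delta)=2^{-O\left((\log\log\Delta)^{2/3}\log\log\log\Delta\right)}.$$
In particular, the number of colors is $O\big(\Delta^2/2^{(\log\Delta)^{1-\eps}}\big)$ for every fixed $\eps>0$. Given a proper $O(\Delta^2)$-coloring, the algorithm takes seven rounds and sends messages of $O(\log\Delta)$ bits.
\end{theorem}

The trade-off of \cite{Mau21} needs $2^{(\log\Delta)^{1-o(1)}}$ extra rounds to reach this palette. Our improvement is asymptotic, and takes effect only for very large $\Delta$. Also, $\delta$ tends to zero, although more slowly than any negative power of $\log\Delta$. We do not settle whether $\Delta^{2-\eps}$ colors are possible in $O(\log^* n)$ rounds for a fixed $\eps>0$.

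The proof reduces coloring to a problem in linear algebra. Let $a,b\in\{0,1\}^k$ be two strings, which we call \emph{keys} and order lexicographically. A \emph{matrix formula} of width $g$ is an expression made of sums and products of $g\times g$ matrices, called its leaves. Each leaf is an arbitrary function of $a$ alone or of $b$ alone. The \emph{size} of the formula is its number of leaves, counted with repetitions.

\begin{definition}
A $(k,g,s)$-\emph{comparator} is a matrix formula $\Phi$ over $\F_2$, of width $g$ and size $s$, such that for all keys $a<b$ in $\{0,1\}^k$,
$$\rank\Phi(a,b)\le g/8\qquad\text{and}\qquad\rank\Phi(b,a)\ge 7g/8.$$
\end{definition}

A comparator with $s^2g\le\frac15\log\Delta$ lets us save a factor of about $2^k$ in the palette. So we need the width to be almost linear in $k$ and, at the same time, the size to be subpolynomial.

\begin{theorem}\label{comp}
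For every integer $t\ge 36$ there is a $(k,g,s)$-comparator with $g$ even and
$$k=2^{t^3},\qquad 2k\le g\le k\cdot 2^{O(t^2\log t)},\qquad s\le 2^{4t^2}.$$
\end{theorem}

\subsection{Related work}

Linial asked whether significantly fewer than $\Delta^2$ colors can be reached deterministically in time polylogarithmic in $n$. Barenboim and Elkin \cite{BE11} showed that they can, and $\Delta+1$ colors are now achievable in $\tilde{O}(\log^{5/3}n)$ rounds \cite{GG24}. On the negative side, Balliu et al.\ \cite{BBD26} recently ruled out $O(\Delta)$-coloring in $o(\log\Delta/\log\log\Delta)+O(\log^* n)$ rounds. See \cite{SV93,KW06,HKMS16,Mau21} for lower bounds on one-round color reduction, and \cite{Kas26} for two rounds.

\paragraph*{Origins of the techniques} Coloring with graphs of polynomials goes back to Linial \cite{Lin92}. We choose keys by the defective coloring step of Kuhn \cite{Kuh09}, and the idea of picking the best translate of a polynomial's graph is due to Barenboim \cite{Bar16} (see also \cite{FK26}). Our comparator searches for the first differing bit using fingerprints, as in the randomized protocols for greater-than \cite{Nis93}. It reads the fingerprints through the interpolation identity of Cook and Mertz \cite{CM24}, which is a form of local decoding of Reed--Muller codes. Comparators are similar in spirit to amortized branching programs \cite{Pot17} and to amortized conditional disclosure of secrets \cite{AA18}. Those constructions handle arbitrary predicates, but they amortize over a number of copies that is at least exponential in the input length, whereas we can afford only an almost linear number.

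\subsection{Technical Overview}

In Linial's algorithm the palette is a plane $F\times F$ over a finite field. A vertex confines itself to a curve, and then picks a point of this curve that lies on none of its neighbors' curves. Thus only half of the bits of a color are used to avoid neighbors. This half must have $\log\Delta$ bits, which gives $\Delta^2$ colors. In return, every edge is protected by both of its endpoints, although one would be enough. If $v$ chose its color before $u$, then all the bits of $u$ would be useful against $v$. However, a constant number of rounds has room for only a constant number of such priority levels.

We show that priorities can be simulated by a change of coordinates, without any waiting. Every vertex takes a key of $k$ bits, and an edge is the responsibility of the endpoint with the smaller key. The palette is a vector space of dimension $4W+g$ over $\F_2$. Each key defines its own coordinates on this space, divided into three blocks of $2W$, $g$ and $2W$ bits. All vertices fix their first blocks simultaneously, then their second blocks, and then their third.

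Suppose that $u$ has a smaller key than its neighbor $v$. Once both first blocks are fixed, at most $2^g$ colors are available to both of them. We arrange that on these colors the second block of $u$ is nearly constant, while the second block of $v$ is nearly injective. Then $u$ knows which few values of its second block to avoid, and afterwards which few values of its third block to avoid. So close to $2W+g$ of its bits are useful against $v$, which is more than half. Neighbors with the same key as $u$ use the same coordinates. Against them we use curves inside each block, which makes half of the bits useful. This is affordable, because they form only about a $2^{-k/2}$ fraction of the neighbors.

It remains to make the coordinates sensitive to the order of the two keys, although each vertex defines them from its own key alone. The first block is a system of linear equations. We design it so that the systems of two different keys, taken together, force the color to be the transcript of a conversation in which the two sides alternately apply matrices to a vector. Such a conversation can evaluate a comparator, and its output is the second block. Linearity matters here. The vertices need the freedom to choose the right-hand sides of their equations, and this only translates the solution set, so it has no effect on ranks.

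Finally, we construct the comparator. Let $\pi$ be the first position in which $a$ and $b$ differ. We write $\pi$ with $t$ digits and find them one at a time. The formula is too small to branch over all values of the digits found so far. Instead, we index the rows of the matrices by a vector space, and store these digits as the permutation matrix that translates by them. Conjugating by this matrix and interpolating along lines evaluates any low-degree polynomial at the stored point. In this way we compare fingerprints of the relevant parts of $a$ and $b$, and obtain the next digit. Different rows use different fingerprint seeds, so the bad seeds cause only an error of small rank. As the stored prefix grows, the strings to be compared get shorter and need fewer seeds. This is why $k^{1+o(1)}$ rows are enough throughout.

\section{Vertex coloring from a comparator}

\subsection{Algorithm description}

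\paragraph*{Preparation} We assume for now that the vertices know $\Delta$. Linial's algorithm \cite{Lin92} computes a proper $O(\Delta^2)$-coloring $\psi$ in $O(\log^* n)$ rounds of CONGEST. If $\Delta$ is below a sufficiently large constant, we output $\psi$. Otherwise, write $\psi(u)$ as $d=O(\log\Delta)$ bits $\psi_1(u),\dots,\psi_d(u)$, and define
$$f_u(z)=\sum_{i=1}^d\psi_i(u)z^i.$$
This is a polynomial over every field of characteristic $2$. If $u$ and $v$ are adjacent, then $f_u-f_v$ is nonconstant, so it takes each value at most $d$ times.

Fix a $(k,g,s)$-comparator $\Phi$ such that $k$ and $g$ are even, and
\begin{equation}\label{fit}
g\ge 2k,\qquad 5s^2g\le\log\Delta.
\end{equation}
Put $T=2s$. By Lemma~\ref{normal} below, we can write
\begin{equation}\label{product}
\Phi(a,b)=M_T(b)\,M_{T-1}(a)\cdots M_2(b)\,M_1(a),
\end{equation}
where $M_i(\cdot)$ is a $w_i\times w_{i-1}$ matrix, $w_0=w_T=g$, and $g\le w_i\le sg$ for all $i$. Let $W$ be the least integer for which
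\begin{equation}\label{defW}
2^{2W+(g+k)/2}>27d^4\Delta.
\end{equation}
By \eqref{fit} we have $2W>\log\Delta-g\ge 4s^2g$, and so $W\ge w_1+\dots+w_T$. Increase $w_1$, by adding zero rows to $M_1$ and zero columns to $M_2$, until $w_1+\dots+w_T=W$.

Identify $\F_2^{w_i}$, as a vector space, with the field $K_i$ of order $2^{w_i}$. Since $k\le w_i$, a key padded with zeros is an element of $K_i$, and different keys give different elements.

\paragraph*{The palette} A color is a tuple
$$c=\big(x_0,\ (x_i,y_i,x_i',y_i')_{1\le i\le T}\big),\qquad x_0\in\F_2^g,\quad x_i,y_i,x_i',y_i'\in K_i.$$
The colors form a vector space $\mathcal{C}$ of dimension $4W+g$ over $\F_2$. For each key $a$ we define the following $\F_2$-linear functions of $c$. Let $\inn_0^a=x_0$, and for $i=1,\dots,T$ let
\begin{align*}
\out_i^a&=M_i(a)\,\inn_{i-1}^a, & P_i^a&=y_i'+a\,y_i+\out_i^a,\\
\inn_i^a&=x_i+\out_i^a, & Q_i^a&=x_i'+a\,x_i+a^2y_i.
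\end{align*}
The products in $P_i^a$ and $Q_i^a$ are taken in $K_i$. The three \emph{blocks} of $c$ with respect to $a$ are
$$L_1^a(c)=(P_i^a,Q_i^a)_{1\le i\le T},\qquad L_2^a(c)=\inn_T^a,\qquad L_3^a(c)=(x_0,\dots,x_{T-1},y_1,\dots,y_T).$$
They have $2W$, $g$ and $2W$ bits, since $w_0=w_T=g$. We view the value of the $j$-th block as a point of a plane $F_j\times F_j$, where $F_1=F_3$ is the field of order $2^W$ and $F_2$ is the field of order $2^{g/2}$.

\paragraph*{Choosing keys} Each vertex $u$ sends $\psi(u)$ to its neighbors. It then picks an element $z$ of the field of order $2^{k/2}$ that minimizes the number of neighbors $v$ with $f_v(z)=f_u(z)$. Its key is $a_u=(z,f_u(z))\in\{0,1\}^k$, which it also sends to its neighbors. A neighbor $v$ of $u$ is called \emph{tied} if $a_v=a_u$, and \emph{senior} if $a_v>a_u$. The vertex $u$ ignores all its other neighbors.

\paragraph*{Processing phases} There are three phases. In phase $j$, each vertex $u$ chooses a value $\mu_j(u)$ for its $j$-th block. The set of colors available to $u$ after phase $j$ is
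$$C_j(u)=\{c\in\mathcal{C}\mid L_i^{a_u}(c)=\mu_i(u)\text{ for all }i\le j\},$$
with $C_0(u)=\mathcal{C}$. A tied or senior neighbor $v$ of $u$ is \emph{$j$-live} if $C_j(u)\cap C_j(v)\ne\emptyset$. For $r\in F_j$, define the curve
$$\Gamma_u(r)=\{(z,f_u(z)+r)\mid z\in F_j\}.$$
For a fixed $u$, these curves partition $F_j\times F_j$. In phase $j$, the vertex $u$ performs two steps.

\begin{enumerate}[(1),leftmargin=*]
\item For each $(j-1)$-live senior neighbor $v$, compute the \emph{conflict set}
$$Z_{u,v}=L_j^{a_u}\big(C_{j-1}(u)\cap C_{j-1}(v)\big)\subseteq F_j\times F_j.$$
Choose an offset $r_u\in F_j$ that minimizes the sum of $|Z_{u,v}\cap\Gamma_u(r_u)|$ over these neighbors. Send $r_u$ to all neighbors.

\item For each $(j-1)$-live tied neighbor $v$, let its conflict set be $Z_{u,v}=\Gamma_v(r_v)$. The \emph{senior load} of a point is the number of $(j-1)$-live senior neighbors whose conflict sets contain it. The \emph{tied load} is defined in the same way.

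Choose a point $\mu_j(u)\in\Gamma_u(r_u)$ at which each of the two loads is at most three times its average over $\Gamma_u(r_u)$. Such a point exists, since by Markov's inequality each condition excludes at most a third of the curve. If $j<3$, send $\mu_j(u)$ to all neighbors.
\end{enumerate}

After the third phase, $u$ outputs the unique color in $C_3(u)$. Choosing keys takes two rounds, and the phases take two, two and one, which makes seven. Every message has $O(\log\Delta)$ bits. Table~\ref{notation} collects the main notation.

\begin{table}[ht]
\centering
\begin{tabular}{|c|l|}
\hline
\textbf{notation} & \textbf{definition}\\\hline
$k,g,s$ & key length, width and size of the comparator $\Phi$\\\hline
$f_u$ & the polynomial of degree at most $d$ that encodes $\psi(u)$\\\hline
$a_u$ & the key of $u$\\\hline
$\mathcal{C}$ & the palette, of dimension $4W+g$ over $\F_2$\\\hline
$L_j^a$ & the $j$-th block with respect to $a$, with values in $F_j\times F_j$\\\hline
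$\mu_j(u)$ & the value that $u$ chooses for its $j$-th block\\\hline
$C_j(u)$ & the colors available to $u$ after phase $j$\\\hline
tied, senior & a neighbor $v$ of $u$ with $a_v=a_u$, respectively $a_v>a_u$\\\hline
$j$-live & tied or senior, and $C_j(u)\cap C_j(v)\ne\emptyset$\\\hline
\end{tabular}
\caption{Notation for the coloring algorithm.}\label{notation}
\end{table}

\subsection{Proof of correctness}

We begin with two facts that make the algorithm well defined. The first is the usual conversion of a formula into an iterated matrix product.

\begin{lemma}\label{normal}
Every matrix formula of width $g$ and size $s$ can be written in the form \eqref{product} with $T=2s$, $w_0=w_T=g$, and $g\le w_i\le sg$ for all $i$.
\end{lemma}
\begin{proof}
We use induction on $s$. A leaf is $I\cdot A(a)$ or $B(b)\cdot I$. For a product of two formulas, concatenate their representations. Both have even length, so the factors still alternate.

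For a sum of two formulas of sizes $s'+s''=s$, extend both representations to length $2s$ by identity factors on the left. Call the resulting factors $M_i'$ and $M_i''$, and take
$$M_1=\begin{pmatrix}M_1'\\M_1''\end{pmatrix},\qquad M_i=\begin{pmatrix}M_i'&0\\0&M_i''\end{pmatrix}\ \ (1<i<2s),\qquad M_{2s}=\begin{pmatrix}M_{2s}'&M_{2s}''\end{pmatrix}.$$
Their product is the required sum, and the inner dimensions are at most $s'g+s''g$.
\end{proof}

\begin{lemma}
For every key $a$, the map $c\mapsto(L_1^a(c),L_2^a(c),L_3^a(c))$ is a bijection. Hence $|C_3(u)|=1$ for every vertex $u$.
\end{lemma}
\begin{proof}
Both sides have $4W+g$ bits, so it suffices to recover $c$ from its blocks. The third block gives $x_0,\dots,x_{T-1}$ and all the $y_i$, and thus $\out_1^a,\dots,\out_T^a$. The second block then gives $x_T$. Finally, the first block gives all the $x_i'$ and $y_i'$.
\end{proof}

The next lemma shows that the first blocks of two different keys evaluate the comparator.

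\begin{lemma}\label{exchange}
Let $a\ne b$ be keys, and let $c\in\ker L_1^a\cap\ker L_1^b$. Then
$$L_2^a(c)=\Phi(a,b)\,x_0\qquad\text{and}\qquad L_2^b(c)=\Phi(b,a)\,x_0.$$
Moreover, if $x_0=0$ then $c=0$.
\end{lemma}
\begin{proof}
Fix $1\le i\le T$. The field $K_i$ has characteristic $2$, so the equations $P_i^a+P_i^b=0$ and $Q_i^a+Q_i^b=0$ read
$$(a+b)\,y_i=\out_i^a+\out_i^b,\qquad (a+b)\,x_i=(a+b)^2\,y_i.$$
As $a+b\ne0$, it follows that
\begin{equation}\label{sum}
x_i=(a+b)\,y_i=\out_i^a+\out_i^b.
\end{equation}
Therefore $\inn_i^a=x_i+\out_i^a=\out_i^b=M_i(b)\,\inn_{i-1}^b$, and in the same way $\inn_i^b=M_i(a)\,\inn_{i-1}^a$. Since $T$ is even and $\inn_0^a=\inn_0^b=x_0$, we obtain
$$\inn_T^a=M_T(b)\,M_{T-1}(a)\cdots M_1(a)\,x_0=\Phi(a,b)\,x_0.$$
The formula for $\inn_T^b$ is symmetric.

If $x_0=0$, the same recursion shows that all the $\out_i^a$ and $\out_i^b$ vanish. Then $x_i=y_i=0$ by \eqref{sum}, and $x_i'=y_i'=0$ because $P_i^a=Q_i^a=0$.
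\end{proof}

\begin{lemma}\label{small}
In phases $2$ and $3$, the conflict set of a senior neighbor has at most $2^{g/8}$ points.
\end{lemma}
\begin{proof}
Let $v$ be a senior neighbor of $u$. Write $a=a_u$ and $b=a_v$, so that $a<b$, and let $\mathcal{N}=\ker L_1^a\cap\ker L_1^b$.

The set $C_1(u)\cap C_1(v)$ is empty or a coset of $\mathcal{N}$. By Lemma~\ref{exchange}, the space $L_2^a(\mathcal{N})$ lies in the image of $\Phi(a,b)$, which has dimension at most $g/8$. This proves the claim for phase $2$.

The set $C_2(u)\cap C_2(v)$ is contained in a coset of $\mathcal{N}\cap\ker L_2^b$. By Lemma~\ref{exchange}, the map $c\mapsto x_0$ embeds this subspace into $\ker\Phi(b,a)$, which has dimension at most $g/8$. So $|C_2(u)\cap C_2(v)|\le2^{g/8}$, which proves the claim for phase $3$.
\end{proof}

We can now count the neighbors that stay live to the end.

\begin{lemma}\label{live}
Every vertex has at most $27d^4\Delta\cdot2^{-2W-(g+k)/2}$ tied neighbors that are $3$-live, and the same bound holds for its senior neighbors.
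\end{lemma}
\begin{proof}
Fix a vertex $u$. Let $N_j^{=}$ and $N_j^{>}$ be the numbers of its $j$-live tied and senior neighbors. Note that a $j$-live neighbor is also $(j-1)$-live.

\begin{itemize}[leftmargin=*]
\item Tied neighbors.

For each neighbor $v$, at most $d$ of the $2^{k/2}$ elements $z$ satisfy $f_v(z)=f_u(z)$. A tied neighbor satisfies this equation at the element that $u$ picked for its key. Hence $N_0^{=}\le d\Delta/2^{k/2}$.

If a tied neighbor $v$ is $j$-live, then $\mu_j(u)=\mu_j(v)\in\Gamma_v(r_v)=Z_{u,v}$. So $N_j^{=}$ is at most the tied load of $\mu_j(u)$. The curves $\Gamma_u(r_u)$ and $\Gamma_v(r_v)$ share at most $d$ points, so the average tied load on $\Gamma_u(r_u)$ is at most $dN_{j-1}^{=}/|F_j|$. Thus $N_j^{=}\le3dN_{j-1}^{=}/|F_j|$, and
$$N_3^{=}\le\frac{d\Delta}{2^{k/2}}\cdot\frac{27d^3}{2^{2W+g/2}}.$$

\item Senior neighbors.

If a senior neighbor $v$ is $j$-live, then any $c\in C_j(u)\cap C_j(v)$ shows that $\mu_j(u)=L_j^{a_u}(c)\in Z_{u,v}$. So $N_j^{>}$ is at most the senior load of $\mu_j(u)$. By Lemma~\ref{small}, each senior conflict set in phase $j$ occupies at most a $\theta_j$ fraction of the plane, where
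$$\theta_1=1,\qquad\theta_2=2^{g/8-g},\qquad\theta_3=2^{g/8-2W}.$$
The average senior load on the plane is therefore at most $\theta_jN_{j-1}^{>}$. The curves partition the plane into equal parts, so by the choice of $r_u$ the same bound holds on $\Gamma_u(r_u)$. Thus $N_j^{>}\le3\theta_jN_{j-1}^{>}$, and
$$N_3^{>}\le27\Delta\cdot2^{-2W-3g/4}.$$
This is within the claimed bound, because $g\ge2k$ implies $3g/4\ge(g+k)/2$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{proper}
The algorithm outputs a proper coloring with $O(d^8\Delta^2/2^k)$ colors.
\end{lemma}
\begin{proof}
By Lemma~\ref{live} and \eqref{defW}, no vertex has a $3$-live neighbor. Let $u$ and $v$ be adjacent, with $a_u\le a_v$. Then $v$ is a tied or senior neighbor of $u$, so $C_3(u)\cap C_3(v)=\emptyset$ and the two colors differ.

By the minimality of $W$, we have $2^{2W+(g+k)/2}\le108d^4\Delta$. Squaring gives $|\mathcal{C}|=2^{4W+g}\le108^2d^8\Delta^2/2^k$.
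\end{proof}

Theorem~\ref{main} now follows from Theorem~\ref{comp}, which is proved in Section~\ref{sec:comp}.

\begin{corollary}\label{final}
With a suitable comparator from Theorem~\ref{comp}, the algorithm uses $O(\Delta^{2-\delta})$ colors, where $\delta=2^{-O((\log\log\Delta)^{2/3}\log\log\log\Delta)}$.
\end{corollary}
\begin{proof}
The comparators of Theorem~\ref{comp} satisfy $\log(5s^2g)\le t^3+\kappa t^2\log t$ for an absolute constant $\kappa$. Put $\xi=\log\log\Delta$, and take the largest integer $t$ with $t^3+\kappa t^2\log t\le\xi$. Since $\Delta$ is sufficiently large, we have $t\ge36$, and \eqref{fit} holds. The maximality of $t$ and the bound $t\le\xi^{1/3}$ give $t^3\ge\xi-O(\xi^{2/3}\log\xi)$. That is,
$$k\ge\log\Delta\cdot2^{-O(\xi^{2/3}\log\xi)}.$$
In particular $d^8=O(2^{k/2})$. By Lemma~\ref{proper} there are $O(\Delta^2/2^{k/2})$ colors, so we may take $\delta=k/(2\log\Delta)$.
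\end{proof}

Lemma~\ref{proper} also gives a sufficient condition for a polynomial saving. Comparators with $s=O(1)$ and even width $2k\le g=O(k)$, for all even $k$, would yield $\Delta^{2-\Omega(1)}$ colors in the same seven rounds. We do not know whether they exist.

\subsection{Removing the knowledge of $\Delta$}

Place a vertex in class $j$ if its degree lies in $(2^{j-1},2^j]$, and give isolated vertices a fixed color. Run the algorithm on all the classes in parallel, with degree bound $2^j$ in class $j$. The palette of class $j$ is placed after those of the smaller classes, so its location depends only on $j$. The classes with $2^j\le\sqrt{\Delta}$ use $O(\Delta)$ colors in total. Every other class has $\log j=\log\log\Delta\pm O(1)$, and so it uses $O(2^{j(2-\delta)})$ colors for a common $\delta$ of the form in Theorem~\ref{main}. These bounds sum to $O(\Delta^{2-\delta})$.

\subsection{From proper to arbdefective colorings}

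The same saving holds for arbdefective colorings, in which each color class is only required to have an orientation of small outdegree.

\begin{corollary}
Let $1\le\beta\le\Delta$ be an integer, and let $p=\Delta/\beta$. In $O(\log^* n)$ rounds, one can deterministically compute a coloring with $O(p^{2-\delta(p)})$ colors, and an orientation of the monochromatic edges with outdegree at most $3\beta$.
\end{corollary}
\begin{proof}
Kuhn \cite{Kuh09} computes in $O(\log^* n)$ rounds an $O(p^2)$-coloring $\psi$ in which every vertex has at most $\beta$ neighbors of its own color. This suffices if $p$ is bounded by a constant. Otherwise, set aside the edges that are monochromatic under $\psi$, and orient them arbitrarily. Run our algorithm on the remaining edges with $d=O(\log p)$, and with $p$ in place of $\Delta$ in \eqref{fit} and \eqref{defW}. The palette is bounded as in Corollary~\ref{final}.

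The proof of Lemma~\ref{live} did not use the value of $W$. So every vertex now has fewer than $\Delta/p=\beta$ neighbors of each kind that are $3$-live. Orient each remaining monochromatic edge towards the larger key, breaking ties arbitrarily. Every such edge points to a $3$-live neighbor, so the total outdegree is at most $3\beta$.
\end{proof}

\section{Comparators with almost linear width}\label{sec:comp}

\subsection{Construction}

\paragraph*{Preparation} Fix $t\ge36$, and put
$$h=2^t,\qquad q=2^{t+6\lceil\log t\rceil},\qquad m=t(t+3).$$
Then $t^6h\le q\le2^{2t}$ and $m\le2t^2$. We build the formula over the field $\F$ of order $q$, and pass to $\F_2$ at the end.

Fix a set $H\subseteq\F$ of size $h$. The elements of $D=H^t$ are called \emph{digits}. There are $B=2^{t^2}\le q^t$ of them, and we order them arbitrarily as $e_1<\dots<e_B$. Index the $k=B^t$ positions of a key by $D^t$, in lexicographic order, so that a key is a function $a\colon D^t\to\{0,1\}$.

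For $j\le t$, every function $D^j\to\F$ agrees with a unique polynomial in $tj$ variables that has degree less than $h$ in each variable. We call this polynomial its \emph{extension}. Its total degree is at most $t^2h$.

The rows and columns of our matrices are indexed by $X=\F^m$, so the matrices act on functions $\phi\colon X\to\F$. At \emph{level} $j$, where $0\le j\le t$, we write a point of $X$ as $(y,z)$ with $y\in\F^{tj}$ and $z\in\F^{m-tj}$. We use three kinds of matrices.
\begin{itemize}[leftmargin=*]
\item For $f\colon X\to\F$, the diagonal matrix $[f]$ is given by $([f]\phi)(x)=f(x)\phi(x)$.
\item For $v\in X$, the translation $R_v$ is given by $(R_v\phi)(x)=\phi(x+v)$. Note that $R_v^2=I$.
\item For $\lambda\in\F\setminus\{0\}$, the dilation $\Lambda_{j,\lambda}$ is given at level $j$ by $(\Lambda_{j,\lambda}\phi)(y,z)=\phi(\lambda y,z)$.
\end{itemize}
For two matrices $S$ and $Y$, define
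$$\Dec_j(S,Y)=\sum_{\lambda\in\F\setminus\{0\}}\Lambda_{j,\lambda}\,S\,Y\,S\,\Lambda_{j,\lambda}^{-1}.$$

\paragraph*{Processing a level} Fix a level $0\le j<t$, and let $\ell=(m-tj)\log q\le4t^3$. Identify the $2^\ell$ values of $z$ with the elements of the field of order $2^\ell$. The \emph{fingerprint} of a bit string $\omega_0\omega_1\cdots$ at $z$ is the field element $\sum_\nu\omega_\nu z^\nu$, written as $\ell$ bits.

For a key $a$, a prefix $y\in D^j$ and an index $1\le i\le B$, let $a|_{y,i}$ be the substring of $a$ on the positions that begin with $y$ and whose next digit is smaller than $e_i$. For $1\le r\le\ell$ and each fixed $z$, let $\hat a_{i,r}(\cdot,z)$ be the extension of the function
$$y\ \longmapsto\ \text{the $r$-th bit of the fingerprint of $a|_{y,i}$ at $z$},$$
whose values are viewed in $\{0,1\}\subseteq\F$. This defines a function $\hat a_{i,r}$ on $X$ that depends on $a$ alone. Define $\hat b_{i,r}$ from $b$ in the same way, and let
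$$\chi_i=\prod_{r=1}^{\ell}\big(1+\hat a_{i,r}+\hat b_{i,r}\big).$$
Let $U_i$ be the translation that adds $e_i$ to the coordinates $tj+1,\dots,tj+t$, and let $U_0$ be the zero matrix. The formula for this level is
$$Y_j=\sum_{i=1}^{B}[\chi_i]\,(U_i-U_{i-1}),\qquad\text{where}\quad[\chi_i]=\prod_{r=1}^{\ell}\big([1+\hat a_{i,r}]+[\hat b_{i,r}]\big).$$
Each $U_i-U_{i-1}$ is a constant matrix, and counts as one leaf.

\paragraph*{Combining the levels} Define
$$\tilde S_0=I,\qquad\tilde S_{j+1}=\tilde S_j\cdot\Dec_j(\tilde S_j,Y_j)\quad(0\le j<t).$$
Let $\hat a$ be the extension of $a$, viewed at level $t$ as a function of $(y,z)$ that ignores $z$. The final formula is
$$\Phi(a,b)=\Dec_t(\tilde S_t,[\hat a]).$$

\subsection{Proof of correctness}

Fix two keys $a\ne b$, and let $\pi=(\pi_1,\dots,\pi_t)\in D^t$ be the first position in which they differ. Thus $a(\pi)=1$ if $a>b$, and $a(\pi)=0$ if $a<b$. Write $\pi_{\le j}=(\pi_1,\dots,\pi_j)$, and let $S_j$ be the translation by $(\pi_{\le j},0)$. We will show that $\tilde S_j-S_j$ has small rank. The first lemma is the identity of Cook and Mertz \cite{CM24}, stated for matrices.

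\begin{lemma}\label{decode}
Let $0\le j\le t$. Suppose that at level $j$ the function $f(y,z)$ is, for each $z$, a polynomial in $y$ of total degree at most $q-2$. Let $U$ be a matrix that commutes with $S_j$ and with every $\Lambda_{j,\lambda}$. Then
$$\Dec_j(S_j,[f]\,U)=[f^*]\,U,\qquad\text{where}\quad f^*(y,z)=f(\pi_{\le j},z).$$
\end{lemma}
\begin{proof}
The matrix $U$ can be moved to the right end of every summand, so we may assume that $U=I$. By the definitions, $\Lambda_{j,\lambda}S_j[f]S_j\Lambda_{j,\lambda}^{-1}$ is the diagonal matrix whose entry at $(y,z)$ is $f(\pi_{\le j}+\lambda y,z)$. For fixed $(y,z)$, this entry is a polynomial in $\lambda$ of degree at most $q-2$, with constant term $f(\pi_{\le j},z)$. Now $\sum_{\lambda\ne0}\lambda^\nu=0$ for $1\le\nu\le q-2$, while $\sum_{\lambda\ne0}1=q-1=1$ in $\F$. So summing over $\lambda$ leaves exactly the constant term.
\end{proof}

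Given the exact translation by the first $j$ digits, level $j$ recovers the next digit up to a small error.

\begin{lemma}\label{digit}
For $0\le j<t$, the matrix $S_j\cdot\Dec_j(S_j,Y_j)-S_{j+1}$ has rank at most $q^{-2t}|X|$.
\end{lemma}
\begin{proof}
Each $\chi_i$ has degree at most $\ell t^2h\le4t^5h\le q-2$ in $y$. Each $U_i$ acts only on $z$, and so it commutes with $S_j$ and with every $\Lambda_{j,\lambda}$. Since $\Dec_j$ is linear in its second argument, Lemma~\ref{decode} gives
$$\Dec_j(S_j,Y_j)=\sum_{i=1}^B[\chi_i^*]\,(U_i-U_{i-1}).$$
As $\pi_{\le j}\in D^j$, the value $\chi_i^*(y,z)$ is $1$ if $a|_{\pi_{\le j},i}$ and $b|_{\pi_{\le j},i}$ have the same fingerprint at $z$, and $0$ otherwise. Let $i_0$ be the index with $\pi_{j+1}=e_{i_0}$. There are two cases.

\begin{itemize}[leftmargin=*]
\item $i\le i_0$.

All positions of the two substrings precede $\pi$, so the substrings are equal and $[\chi_i^*]=I$. These terms telescope to $U_{i_0}$.

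\item $i>i_0$.

The two substrings contain the position $\pi$, so they differ. Their length is at most $B^{t-j}\le q^{t(t-j)}$. The difference of their fingerprints is thus a nonzero polynomial in $z$ with at most $q^{t(t-j)}$ roots. There are $q^{m-tj}=q^{t(t-j)+3t}$ values of $z$, so $\rank[\chi_i^*]\le q^{-3t}|X|$.
\end{itemize}
The second case covers at most $B\le q^t$ terms. Hence $\Dec_j(S_j,Y_j)-U_{i_0}$ has rank at most $q^{-2t}|X|$. The lemma follows because $S_jU_{i_0}=S_{j+1}$.
\end{proof}

Next, we bound how the errors accumulate over the levels.

\begin{lemma}\label{error}
The matrix $\Phi(a,b)-a(\pi)I$ has rank at most $|X|/8$.
\end{lemma}
\begin{proof}
Rank is subadditive, and $A_1'A_2'-A_1A_2=(A_1'-A_1)A_2'+A_1(A_2'-A_2)$. It follows that replacing $N$ occurrences of a matrix $S$ in a formula by $\tilde S$ changes its value by a matrix of rank at most $N\cdot\rank(\tilde S-S)$.

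Let $\eps_j=\rank(\tilde S_j-S_j)/|X|$, so that $\eps_0=0$. The definition of $\tilde S_{j+1}$ has $2q-1$ occurrences of $\tilde S_j$. Together with Lemma~\ref{digit}, this gives
$$\eps_{j+1}\le(2q-1)\,\eps_j+q^{-2t}.$$
By induction, $\eps_j\le(2q)^{j-1}q^{-2t}$ for $1\le j\le t$.

The degree of $\hat a$ is at most $t^2h\le q-2$, so Lemma~\ref{decode} gives $\Dec_t(S_t,[\hat a])=a(\pi)I$. The definition of $\Phi$ has fewer than $2q$ occurrences of $\tilde S_t$. Therefore
$$\rank\big(\Phi(a,b)-a(\pi)I\big)\le2q\,\eps_t|X|\le(2/q)^t|X|\le|X|/8.\qedhere$$
\end{proof}

\begin{lemma}\label{size}
The formula $\Phi$ has size at most $2^{4t^2}$.
\end{lemma}
\begin{proof}
The formula $Y_j$ has size $B(2\ell+1)\le Bq$. Let $s_j$ be the size of $\tilde S_j$. Then $s_0=1$, and
$$s_{j+1}\le s_j+(q-1)(2s_j+2+Bq)\le(2q-1)s_j+Bq^2.$$
By induction, $s_j\le(2q)^jBq^2$. So the size of $\Phi$ is $(q-1)(2s_t+3)\le(2q)^{t+1}Bq^2$. Since $q\le2^{2t}$, its logarithm is at most $3t^2+7t+1\le4t^2$.
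\end{proof}

Passing to $\F_2$ completes the proof of Theorem~\ref{comp}.

\begin{corollary}
Viewed over $\F_2$, the formula $\Phi$ is a comparator with the parameters stated in Theorem~\ref{comp}.
\end{corollary}
\begin{proof}
Fix a basis of $\F$ over $\F_2$, and regard every leaf as an $\F_2$-linear map. This preserves sums and products, and multiplies the width and all ranks by $\log q$. The width becomes $g=q^m\log q$, which is even and at least $2^{tm}\ge2k$. Also,
$$\log g=(t^2+3t)(t+6\lceil\log t\rceil)+\log\log q=t^3+O(t^2\log t).$$
By Lemma~\ref{error}, the rank of $\Phi(a,b)$ is at most $g/8$ when $a<b$, and at least $7g/8$ when $a>b$. The size is bounded by Lemma~\ref{size}.
\end{proof}

\begin{thebibliography}{HKMS16}

\bibitem[AA18]{AA18} B.~Applebaum and B.~Arkis. On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate. In \emph{TCC}, 2018.

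\bibitem[Bar16]{Bar16} L.~Barenboim. Deterministic $(\Delta+1)$-coloring in sublinear (in $\Delta$) time in static, dynamic, and faulty networks. \emph{J. ACM}, 63(5), 2016.

\bibitem[BBD$^+$26]{BBD26} A.~Balliu, S.~Brandt, F.~d'Amore, K.~Kashyap, F.~Kuhn, Y.~Maus, D.~Olivetti, G.~Schmid, and J.~Suomela. A lower bound for distributed vertex coloring. arXiv:2612.21181, 2026.

\bibitem[BE11]{BE11} L.~Barenboim and M.~Elkin. Deterministic distributed vertex coloring in polylogarithmic time. \emph{J. ACM}, 58(5), 2011.

\bibitem[BEG18]{BEG18} L.~Barenboim, M.~Elkin, and U.~Goldenberg. Locally-iterative distributed $(\Delta+1)$-coloring below Szegedy--Vishwanathan barrier, and applications to self-stabilization and to restricted-bandwidth models. In \emph{PODC}, 2018.

\bibitem[BEK14]{BEK14} L.~Barenboim, M.~Elkin, and F.~Kuhn. Distributed $(\Delta+1)$-coloring in linear (in $\Delta$) time. \emph{SIAM J. Comput.}, 43(1), 2014.

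\bibitem[CM24]{CM24} J.~Cook and I.~Mertz. Tree evaluation is in space $O(\log n\cdot\log\log n)$. In \emph{STOC}, 2024.

\bibitem[FHK16]{FHK16} P.~Fraigniaud, M.~Heinrich, and A.~Kosowski. Local conflict coloring. In \emph{FOCS}, 2016.

\bibitem[FK26]{FK26} M.~Fuchs and F.~Kuhn. Distributed $(\Delta+1)$-coloring in $O(\sqrt{\Delta}+\log^* n)$ rounds. arXiv:2610.16575, 2026.

\bibitem[GG24]{GG24} M.~Ghaffari and C.~Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. In \emph{FOCS}, 2024.

\bibitem[HKMS16]{HKMS16} D.~Hefetz, F.~Kuhn, Y.~Maus, and A.~Steger. Polynomial lower bound for distributed graph coloring in a weak LOCAL model. In \emph{DISC}, 2016.

\bibitem[K$^+$26]{Kas26} K.~Kashyap et al. Distributed color reduction beyond iterated one-round algorithms. arXiv:2612.21141, 2026.

\bibitem[Kuh09]{Kuh09} F.~Kuhn. Weak graph colorings: distributed algorithms and applications. In \emph{SPAA}, 2009.

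\bibitem[KW06]{KW06} F.~Kuhn and R.~Wattenhofer. On the complexity of distributed graph coloring. In \emph{PODC}, 2006.

\bibitem[Lin92]{Lin92} N.~Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 21(1), 1992. Preliminary version in \emph{FOCS}, 1987.

\bibitem[Mau21]{Mau21} Y.~Maus. Distributed graph coloring made easy. In \emph{SPAA}, 2021. arXiv:2105.05575.

\bibitem[MT20]{MT20} Y.~Maus and T.~Tonoyan. Local conflict coloring revisited: Linial for lists. In \emph{DISC}, 2020.

\bibitem[Nis93]{Nis93} N.~Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, volume~1, 1993.

\bibitem[Pel00]{Pel00} D.~Peleg. \emph{Distributed Computing: A Locality-Sensitive Approach}. SIAM, 2000.

\bibitem[Pot17]{Pot17} A.~Potechin. A note on amortized branching program complexity. In \emph{CCC}, 2017.

\bibitem[SV93]{SV93} M.~Szegedy and S.~Vishwanathan. Locality based graph coloring. In \emph{STOC}, 1993.

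\end{thebibliography}

\end{document}
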